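\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Identification and Integrability in Matching Models\\ with Unobserved Transfers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Empirical studies of matching markets usually assume that the distribution of unobserved tastes is known and that utility is perfectly transferable. We show that the separable model needs neither assumption when the numbers of agents of each type vary across markets. With at least two types on each side, matching patterns alone identify the joint distribution of each type's tastes and the Pareto frontier of each couple, up to scale, location, and tastes that can never affect a choice. Transferable utility is therefore testable without parametric assumptions. Under an observable rank condition, we also give necessary and sufficient conditions for a matching function to be locally generated by a separable model. Identification of tastes survives bounded unobserved differences between markets, even when these are correlated with populations. The missing transfers solve a system of partial differential equations, and symmetry of cross-derivatives converts them into utilities.

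JEL Codes: C14, C78, J12.
\end{abstract}

\section{Introduction}

Since Choo and Siow 2006, much empirical work on marriage markets has used the separable matching model. In this model people have unobserved tastes for the observable types of potential partners, and unobserved transfers clear the market. Applications normally fix two things in advance: the distribution of tastes, typically logit, and the rate at which partners can transfer utility, typically one-for-one. Conclusions about sorting and welfare depend on these choices. Can tastes and transfer technologies instead be \textit{learned}, by comparing markets with different populations? And which relations between populations and matches are compatible with the model at all? These are the identification and integrability problems for matching. As far as we know, both have remained open, even under transferable utility (TU).

Galichon and Salani\'{e} 2022 identify the TU surplus from one market when the taste distributions are known. Galichon, Kominers and Weber 2019 extend the model to imperfectly transferable utility, and work with known distributions and parametric frontiers in estimation. Gualdani and Sinha 2023 show that one market is uninformative about the surplus if tastes are unrestricted, and that the bounds remain wide under several nonparametric restrictions. The multi-market results of Fox 2010, Fox, Yang and Hsu 2018 and Sinha 2018 avoid parametric distributions, but they maintain TU and use observed characteristics that shift the surplus. Chiappori, Salani\'{e} and Weiss 2017 compare cohorts with different populations, as we do, and estimate scale parameters within the logit family. Chiappori, Nguyen and Salani\'{e} 2026 give a recent account of the TU literature. On the integrability side, Decker et al 2013 derive comparative statics of the logit model, and Echenique et al 2013 give revealed preference conditions for aggregate matchings without taste shocks.

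Our first result describes exactly which separable models generate the same relation between populations and matches. Taste distributions and frontiers are both nonparametric, tastes may be arbitrarily correlated across partner types, and no transfers or utility shifters are observed. Two models are observationally equivalent if and only if they differ by units of utility, by location normalizations, and by the distribution of tastes too negative ever to matter. No rank or completeness condition is required. Our second result gives necessary and sufficient conditions for a given matching function to come from such a model near a market that satisfies a rank condition. Both results yield distribution-free tests of TU. We then allow frontiers to differ across markets in unobserved ways.

The method comes from Bhattacharya 2021, who studies multinomial choice with income effects. He shows that ratios of cross-derivatives of choice probabilities equal ratios of marginal utilities, and recovers utilities and heterogeneity by solving first-order partial differential equations (PDEs). His argument differentiates with respect to observed prices. In a matching market the prices are missing, and our main step is to reconstruct them: the transfer in a given type of couple is, up to relabelling, the only quantity that can be computed both from the men's choice probabilities and from the women's. This step is related in spirit to the recovery of the sharing rule in Chiappori 1992, and its local form uses the separability criterion of Leontief 1947.

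Section 2 sets out the model and states Theorems 1 and 2, followed by their consequences for TU. Section 3 takes up limited variation in populations, unobserved differences between markets, and welfare. Section 4 concludes. The appendix collects four auxiliary results and the main proofs. Throughout, ``smooth'' means infinitely differentiable, and observed market characteristics are held fixed.

\section{Set-up and Key Results}

There are men of types $x=1,\dots,X$ and women of types $y=1,\dots,Y$, with $X,Y\geq 2$. A \textit{market} is a vector $(n,m)$ of strictly positive masses $n_x$ and $m_y$. Couples of type $(x,y)$ form on terms $t_{xy}\in\mathbb{R}$, which may stand for a payment or for any other concession. A man of type $x$ gets $u_{xy}(t_{xy})+\varepsilon^x_y$ from a woman of type $y$. A woman of type $y$ gets $v_{xy}(t_{xy})+\eta^y_x$ from a man of type $x$. Singles get zero. The taste vectors $\varepsilon^x\in\mathbb{R}^Y$ and $\eta^y\in\mathbb{R}^X$ vary across individuals.

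For $U\in\mathbb{R}^Y$, let $Q^x_y(U)$ be the probability that option $y\in\{0,\dots,Y\}$ maximizes $U_y+\varepsilon^x_y$, where option $0$ is singlehood and $U_0=\varepsilon_0^x=0$. Write $Q^x=(Q^x_1,\dots,Q^x_Y)$, and define $R^y(V)$ for women in the same way. A \textit{structure} is a collection of taste distributions and functions $u_{xy},v_{xy}$ satisfying the following.

\begin{quote}
(A1): Each taste vector has a continuous, strictly positive density, and its choice probabilities are smooth.

(A2): $u_{xy}$ and $v_{xy}$ are smooth, with $u_{xy}'>0>v_{xy}'$. Moreover $u_{xy}(t)\to-\infty$ as $t\to-\infty$, and $v_{xy}(t)\to-\infty$ as $t\to+\infty$.
\end{quote}

The curve $\mathcal{F}_{xy}=\{(u_{xy}(t),v_{xy}(t)):t\in\mathbb{R}\}$ is the couple's \textit{frontier}. The structure is TU if each $u_{xy}+v_{xy}$ equals a constant $\Phi_{xy}$. The suprema $\bar u_{xy}$ and $\bar v_{xy}$ of $u_{xy}$ and $v_{xy}$ may be finite, so frontiers such as $e^U+e^V=1$ are covered. Fully non-transferable utility is not.

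Given terms $t=(t_{xy})$, let $U^x=(u_{xy}(t_{xy}))_y$ and $V^y=(v_{xy}(t_{xy}))_x$. An \textit{equilibrium} is a $t$ such that
\begin{equation}
n_xQ^x_y(U^x)=m_yR^y_x(V^y)\quad\text{for all }x,y. \label{eq}
\end{equation}
This is the aggregate equilibrium of Galichon, Kominers and Weber 2019. It exists, is unique, and is smooth in $(n,m)$ (Result 3 in the appendix). The common value in (\ref{eq}) is the mass of couples $\mu_{xy}(n,m)$, and $\mu$ is called the \textit{matching function}. The analyst observes $\mu$, and hence the vectors
\[
q^x=(\mu_{xy}/n_x)_{y},\qquad r^y=(\mu_{xy}/m_y)_{x}.
\]

\textbf{Motivation}: Only relative populations matter, so markets vary in $d=X+Y-1$ dimensions. The pair $(q^x,r^y)$ has $d+1$ coordinates, and must therefore satisfy some equation. The model says what this equation is. The vector $q^x$ determines $U^x$, the vector $r^y$ determines $V^y$, and the point $(U^x_y,V^y_x)$ lies on $\mathcal{F}_{xy}$. Thus two markets with the same $r^y$ have the same $t_{xy}$, however much $q^x$ differs between them. Holding $r^y$ fixed and letting $q^x$ move traces out a level set of $U^x_y$.

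Level sets determine each utility only up to a monotone transformation. But the Jacobian of $Q^x$ is symmetric in the true utilities, and separate nonlinear transformations of these would destroy the symmetry. This fixes the cardinal scale.\smallskip

\textbf{Main Results}: For this reasoning to work, populations must generate enough movement in $q^x$ at fixed $r^y$. The first result shows that they always do.

\begin{lemma}
Fix a structure and a pair $(x,y)$. Assign arbitrary real values to the $X+Y-1$ terms in row $x$ and column $y$ of the matrix $t$. Then there is a market whose equilibrium takes these values. (\textbf{Proof in Appendix})
\end{lemma}

A man with $\varepsilon^x_y\leq-\bar u_{xy}$ never chooses type $y$, on any terms. No data can reveal how far below this threshold his taste lies. Define therefore the censored tastes
\[
\varepsilon^{x*}_y=\max\{\varepsilon^x_y,-\bar u_{xy}\},\qquad \eta^{y*}_x=\max\{\eta^y_x,-\bar v_{xy}\}.
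\]
When the suprema are infinite, as under TU, there is no censoring.

\begin{theorem}
Two structures, the second marked by tildes, have the same matching function if and only if there are constants $\alpha_x,\beta_y>0$ and $\gamma_{xy},\delta_{xy}\in\mathbb{R}$ such that

(a) each $\tilde{\mathcal{F}}_{xy}$ is the image of $\mathcal{F}_{xy}$ under $(U,V)\mapsto(\alpha_xU+\gamma_{xy},\,\beta_yV+\delta_{xy})$;

(b) each vector $\tilde\varepsilon^{x*}$ is distributed as $(\alpha_x\varepsilon^{x*}_y-\gamma_{xy})_y$, and each vector $\tilde\eta^{y*}$ is distributed as $(\beta_y\eta^{y*}_x-\delta_{xy})_x$.

In that case the equilibrium utilities of the two structures are related by the map in (a) in every market. (\textbf{Proof in Appendix})
\end{theorem}

The constants $\alpha_x,\beta_y$ are units of utility, and $\gamma_{xy},\delta_{xy}$ move a constant between systematic utility and tastes. These normalizations would be needed even if transfers were observed. Everything else is identified, including the curvature of the frontiers, the dependence among tastes, and the point on each frontier that each market selects.

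\begin{remark}
Two types on each side are needed. If $Y=1$, take any increasing smooth diffeomorphism $\lambda$ of $\mathbb{R}$. Replacing $u_{x1}$ by $\lambda\circ u_{x1}$ and $\varepsilon^x_1$ by $-\lambda(-\varepsilon^x_1)$ changes no choice, but bends the frontier.
\end{remark}

\subsection{Integrability}

We now start from a smooth function $\mu$ that need not come from any model. Suppose it is homogeneous of degree one and gives positive masses of all couples and singles. Set $n_1=1$, and collect the remaining populations in $z\in\mathbb{R}^d$. Call a market $z^0$ \textit{regular} if, for every $(x,y)$, the $(d+1)\times d$ matrix that stacks the Jacobians $Dq^x$ and $Dr^y$ has rank $d$ at $z^0$. Near such a market the equation
\begin{equation}
(a^{xy})^{\prime}Dq^x+(b^{xy})^{\prime}Dr^y=0 \label{null}
\end{equation}
has a nonzero solution $(a^{xy},b^{xy})\in\mathbb{R}^Y\times\mathbb{R}^X$, unique up to a scalar. It is given by the signed maximal minors of the stacked matrix, so it is an explicit function of the data. Our first condition is the following.

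\begin{quote}
(i) The solutions of (\ref{null}) can be chosen with strictly positive entries. The square matrices $(a^{xy}_k)_{y,k}$ and $(b^{xy}_l)_{x,l}$ are nonsingular. Each ratio $a^{xy}_k/a^{xy}_y$ depends on the market only through $q^x$.
\end{quote}

Under (i), the following linear first-order PDEs for a function $\tau_{xy}(q)$ have observable coefficients:
\begin{equation}
\frac{\partial\tau_{xy}}{\partial q_k}-\frac{a^{xy}_k}{a^{xy}_y}\,\frac{\partial\tau_{xy}}{\partial q_y}=0,\qquad k\neq y. \label{pde}
\end{equation}
Their solution is the missing transfer.

\begin{lemma}
Suppose (i) holds near a regular market. Then, locally, there are smooth functions $\tau_{xy}$ and $\sigma_{xy}$ such that $\tau_{xy}(q^x(z))=\sigma_{xy}(r^y(z))$ and $(\nabla\tau_{xy},-\nabla\sigma_{xy})$ is a positive multiple of $(a^{xy},b^{xy})$. The pair is unique up to a common smooth transformation with positive derivative. (\textbf{Proof in Appendix})
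\end{lemma}

Define $t_{xy}(z)=\tau_{xy}(q^x(z))$. The nonsingularity in (i) lets us invert $(\tau_{xy})_y$ and $(\sigma_{xy})_x$ locally, and write
\[
q^x=\hat Q^x(t_{x1},\dots,t_{xY}),\qquad r^y=\hat R^y(t_{1y},\dots,t_{Xy}).
\]
Let $\hat Q^x_0$ and $\hat R^y_0$ be the corresponding shares of singles. For a set $S$ of arguments, $\partial_S$ denotes differentiation once in each of them. The remaining conditions are as follows.

\begin{quote}
(ii) There are smooth positive functions $g_{xy},h_{xy}$ of $t_{xy}$ alone such that, for all $k\neq y$ and $l\neq x$,
\[
g_{xy}\frac{\partial\hat Q^x_y}{\partial t_{xk}}=g_{xk}\frac{\partial\hat Q^x_k}{\partial t_{xy}},\qquad
h_{xy}\frac{\partial\hat R^y_x}{\partial t_{ly}}=h_{ly}\frac{\partial\hat R^y_l}{\partial t_{xy}}.
\]

(iii) For every option $j$, including singlehood, and every nonempty set $S$ of partner types not containing $j$, we have $(-1)^{|S|}\partial_S\hat Q^x_j>0$ and $\partial_S\hat R^y_j>0$.
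\end{quote}

Neither condition depends on which pair is chosen in Lemma 2, because a relabelling multiplies each derivative with respect to $t_{xy}$ by a positive function of $t_{xy}$. Condition (ii) is the product form of Bhattacharya's Slutsky invariance, applied to the reconstructed transfers. Condition (iii) is the sign condition of Daly and Zachary 1978 and McFadden 1981. Condition (i) is what ties the two sides of the market together.

\begin{theorem}
Let $z^0$ be regular. Then $\mu$ coincides near $z^0$ with the matching function of some structure if and only if (i)--(iii) hold near $z^0$. The structure can be chosen TU if and only if (ii) can also be satisfied with $g_{xy}=h_{xy}$ for all $x,y$.

In every rationalizing structure, the equilibrium utilities near $z^0$ are
\begin{equation}
U^x_y=\alpha_x\int^{t_{xy}(z)}g_{xy}(s)\,ds+\gamma_{xy},\qquad
V^y_x=-\beta_y\int^{t_{xy}(z)}h_{xy}(s)\,ds+\delta_{xy}, \label{util}
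\end{equation}
for some constants $\alpha_x,\beta_y>0$ and $\gamma_{xy},\delta_{xy}$. (\textbf{Proof in Appendix})
\end{theorem}

\subsection{Transferable Utility}

Because the frontiers are identified, one can check whether they are consistent with TU.

\begin{proposition}
(a) The matching function of a structure can be generated by a TU structure if and only if there are $\alpha_x,\beta_y>0$ such that every function $\alpha_xu_{xy}+\beta_yv_{xy}$ is constant.

(b) Among TU structures in which each coordinate of each taste vector has median zero, the matching function identifies $\Phi$ and all taste distributions up to one common positive factor.

(c) At a regular market, the slopes $s_{xy}=-v_{xy}'/u_{xy}'$ at the equilibrium terms satisfy
\begin{equation}
\frac{s_{11}s_{22}}{s_{12}s_{21}}
=\frac{a^{11}_2\,a^{22}_1\,b^{12}_2\,b^{21}_1}{a^{12}_1\,a^{21}_2\,b^{11}_2\,b^{22}_1}, \label{cross}
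\end{equation}
and likewise for any two types on each side. Under TU, the observable right-hand side equals one.
\end{proposition}

\begin{proof}
In (a), necessity follows from Theorem 1(a). For sufficiency, multiply each type's utilities and tastes by $\alpha_x$ or $\beta_y$. In (b), the map in Theorem 1(a) preserves a line of slope $-1$ only if $\alpha_x=\beta_y$, so all these constants are equal. The medians then force $\gamma=\delta=0$.

For (c), let $H^x$ and $L^y$ be the inverses of the Jacobians of $Q^x$ and $R^y$. They are symmetric with positive entries (Result 1). Across markets $dU^x=H^xdq^x$, $dV^y=L^ydr^y$ and $dV^y_x=-s_{xy}\,dU^x_y$. Uniqueness in (\ref{null}) gives
\[
a^{xy}_k=c_{xy}s_{xy}H^x_{yk},\qquad b^{xy}_l=c_{xy}L^y_{xl}
\]
for nonzero scalars $c_{xy}$. On substituting into (\ref{cross}), the $c_{xy}$ cancel, and the entries of $H^x$ and $L^y$ cancel by symmetry.
\end{proof}

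As an illustration, take the constant-returns case of the Cobb-Douglas matching function of Mourifi\'{e} and Siow 2021,
\[
\mu_{xy}=C_{xy}\,\mu_{x0}^{\theta_{xy}}\mu_{0y}^{1-\theta_{xy}},\qquad 0<\theta_{xy}<1,
\]
where $\mu_{x0}$ and $\mu_{0y}$ are the masses of singles. It is generated by logit tastes and the frontiers $\theta_{xy}U+(1-\theta_{xy})V=\ln C_{xy}$. By Theorem 1, \textit{every} structure that generates it has logit tastes, up to scale and location. By Proposition 1, it is compatible with TU exactly when $\theta_{xy}/(1-\theta_{xy})$ has the form $\alpha_x/\beta_y$.

\section{Further Points}

\subsection{Limited Variation in Populations}

Theorem 1 uses all markets. Two versions need only a small open set of them.

First, (\ref{util}) identifies utilities, and hence an arc of each frontier, from any neighbourhood of a regular market. Since $Q^x_0(U)=\Pr(\varepsilon^x\leq-U)$, it also identifies the distribution function of $\varepsilon^x$ near the equilibrium value of $-U^x$, and similarly for women. Thus no extreme populations are needed to learn about the people who are at the margin in the observed markets.

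Second, call a structure analytic if all $Q^x,R^y,u_{xy},v_{xy}$ are real-analytic. Its matching function is then analytic (Result 3). Two such matching functions that agree on an open set agree everywhere. So among analytic structures, Theorem 1 holds in full with data from any nonempty open set of markets.

Regularity is also generic for analytic structures. By Result 1(b), the rank condition for $(x,y)$ says that the map from $z$ to row $x$ and column $y$ of $t$ has a nonsingular Jacobian. This map is onto $\mathbb{R}^d$ by Lemma 1, so by Sard's theorem its Jacobian determinant is not identically zero. Being analytic, the determinant is nonzero on an open dense set. Intersecting over the finitely many pairs shows that regular markets are open and dense.

\subsection{Unobserved Differences between Markets}

Markets may differ in more than their populations, and people may move to places where the gains from marriage are high. Suppose therefore that the frontiers depend on an unobserved state $\omega$ in a compact metric space $\Omega$, while the taste distributions are common to all markets. Specifically, let
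\[
u_{xy}(t)=t,\qquad v_{xy}(t)=\phi_{xy}(t,\omega),
\]
where each $\phi_{xy}(\cdot,\omega)$ is a smooth bijection of $\mathbb{R}$ with negative derivative, and $\phi_{xy}$ and $\partial\phi_{xy}/\partial t$ are continuous in $(t,\omega)$. Assume that the distribution of $(n,m,\omega)$ across markets has support $\mathbb{R}_{++}^{X+Y}\times\Omega$. It is otherwise unrestricted, so $\omega$ need not be independent of populations. Neither $\Omega$ nor $\phi$ is known.

\begin{proposition}
Suppose two such models generate the same joint distribution of $(n,m,\mu)$. Then their taste distributions are related as in Theorem 1(b), without censoring, and the utilities they assign to each observed market are related by the map in Theorem 1(a). If both models are TU in every state, then all $\alpha_x$ and $\beta_y$ are equal. (\textbf{Proof in Appendix})
\end{proposition}

Under TU, each market's own surplus matrix is thus identified up to the normalizations. The argument uses the boundary of the support of the data, so it is likely to be more demanding in practice than Theorem 1. Some restriction on the shocks is unavoidable. If the surplus may be any matrix and may depend arbitrarily on populations, then the inversion of Galichon and Salani\'{e} 2022 fits the data with any taste distributions.

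\subsection{Empirical Implications: Sorting and Welfare}

Under TU and the median normalization, Proposition 1(b) identifies the signs and ratios of all the complementarities $\Phi_{xy}+\Phi_{x'y'}-\Phi_{xy'}-\Phi_{x'y}$. These are the parameters for which Gualdani and Sinha 2023 obtain wide bounds from a single market.

Welfare comparisons need neither TU nor a location normalization. The gradient of the expected utility of type $x$ with respect to $U^x$ is $Q^x$. The change in expected utility between two markets is therefore $\int\sum_yq^x_y\,dU^x_y$ along any path of markets joining them. Theorem 1 identifies this up to the unit $\alpha_x$. In particular, matching patterns reveal which types gain and which lose from a change in the sex ratio or in educational attainment.

\section{Conclusion}

Variation in populations identifies the separable matching model, including its taste distributions and its Pareto frontiers, without data on transfers. It also makes transferable utility a testable hypothesis and yields local necessary and sufficient conditions for the model itself. Three questions remain. Our integrability theorem is local and assumes regularity, so a global characterization is still lacking. We have not treated unbounded market-level shocks that are independent of populations. Finally, the results concern population quantities, and estimation from finitely many markets requires further work.

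\begin{center}
{\Large References}
\end{center}

\begin{enumerate}
\item Berry, S., Gandhi, A. and Haile, P., 2013. Connected substitutes and invertibility of demand. Econometrica, 81(5), pp.2087-2111.

\item Bhattacharya, D., 2021. Integrability and identification in multinomial choice models. Working paper, version of May 5; first posted on arXiv in 2019.

\item Chiappori, P.-A., 1992. Collective labor supply and welfare. Journal of Political Economy, 100(3), pp.437-467.

\item Chiappori, P.-A., Nguyen, D.L. and Salani\'{e}, B., 2026. The econometrics of matching with transferable utility: A progress report. arXiv:2604.16127.

\item Chiappori, P.-A., Salani\'{e}, B. and Weiss, Y., 2017. Partner choice, investment in children, and the marital college premium. American Economic Review, 107(8), pp.2109-2167.

\item Choo, E. and Siow, A., 2006. Who marries whom and why. Journal of Political Economy, 114(1), pp.175-201.

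\item Daly, A. and Zachary, S., 1978. Improved multiple choice models. In Hensher, D. and Dalvi, Q. (Eds.), Determinants of Travel Choice.

\item Decker, C., Lieb, E., McCann, R. and Stephens, B., 2013. Unique equilibria and substitution effects in a stochastic model of the marriage market. Journal of Economic Theory, 148(2), pp.778-792.

\item Echenique, F., Lee, S., Shum, M. and Yenmez, M.B., 2013. The revealed preference theory of stable and extremal stable matchings. Econometrica, 81(1), pp.153-171.

\item Fox, J., 2010. Identification in matching games. Quantitative Economics, 1(2), pp.203-254.

\item Fox, J., Yang, C. and Hsu, D., 2018. Unobserved heterogeneity in matching games. Journal of Political Economy, 126(4), pp.1339-1373.

\item Galichon, A., Kominers, S.D. and Weber, S., 2019. Costly concessions: An empirical framework for matching with imperfectly transferable utility. Journal of Political Economy, 127(6), pp.2875-2925.

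\item Galichon, A. and Salani\'{e}, B., 2022. Cupid's invisible hand: Social surplus and identification in matching models. Review of Economic Studies, 89(5), pp.2600-2629.

\item Gualdani, C. and Sinha, S., 2023. Partial identification in matching models for the marriage market. Journal of Political Economy, 131(5); arXiv:1902.05610.

\item Koning, R. and Ridder, G., 2003. Discrete choice and stochastic utility maximization. Econometrics Journal, 6(1), pp.1-27.

\item Leontief, W., 1947. Introduction to a theory of the internal structure of functional relationships. Econometrica, 15(4), pp.361-373.

\item McFadden, D., 1981. Econometric models of probabilistic choice. In Manski, C. and McFadden, D. (Eds.), Structural Analysis of Discrete Data with Econometric Applications, MIT Press.

\item Mourifi\'{e}, I. and Siow, A., 2021. The Cobb-Douglas marriage matching function: Marriage matching with peer and scale effects. Journal of Labor Economics, 39(S1).

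\item Sinha, S., 2018. Identification in one-to-one matching models with nonparametric unobservables. Toulouse School of Economics Working Paper 18-897.
\end{enumerate}

\section{Appendix}

We begin with four auxiliary results. The first three are standard, and the fourth is a local form of the Daly-Zachary theorem (c.f. Koning and Ridder 2003 on local compatibility with random utility). We prove each in the form used here. Note that the model is symmetric under exchanging the sexes and replacing $t$ by $-t$.\medskip

\textbf{Result 1 (Additive Random Utility)}: \textit{Let $\varepsilon\in\mathbb{R}^J$ satisfy (A1), with choice probabilities $Q_0,\dots,Q_J$, and put $Q=(Q_1,\dots,Q_J)$.}

\textit{(a) $(-1)^{|S|}\partial_SQ_j>0$ for $0\leq j\leq J$ and $S\subseteq\{1,\dots,J\}\setminus\{j\}$.}

\textit{(b) The Jacobian $DQ$ is symmetric and positive definite, and its inverse has strictly positive entries. The map $Q$ is a diffeomorphism onto an open set.}

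\textit{(c) Call $\max_{0\leq k\leq J}U_k-U_j$ the gap of option $j$. Along any sequence, $Q_j$ stays bounded away from zero if the gap is bounded, and tends to zero if the gap tends to infinity.}\smallskip

\begin{proof}
$Q_j$ is the distribution function of $(\varepsilon_k-\varepsilon_j)_{k\neq j}$, evaluated at $(U_j-U_k)_{k\neq j}$. This random vector has a continuous positive density, which gives (c). It also shows that $(-1)^{|S|}$ times the mixed difference of $Q_j$ in the variables $S$, with small step $\Delta$, is at least a positive constant times $\Delta^{|S|}$. This gives (a).

By dominated convergence, $Q$ is the gradient of $E[\max_k(U_k+\varepsilon_k)-\max_k\varepsilon_k]$, so $DQ$ is symmetric. By (a), its off-diagonal entries are negative and its column sums $-\partial_kQ_0$ are positive. Hence it is positive definite, and $Q$ is an injective local diffeomorphism. For large $c$ we can write $DQ=c(I-N)$, where $N$ has positive entries and column sums below one. The inverse $c^{-1}\sum_{i\geq0}N^i$ then has positive entries.
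\end{proof}

\textbf{Result 2 (Truncated Equations)}: \textit{Let $Z:[-K,K]^N\to\mathbb{R}^N$ be continuous. There is a point $t$ in the cube such that $Z_i(t)\leq0$ whenever $t_i>-K$, and $Z_i(t)\geq0$ whenever $t_i<K$. In particular, $Z(t)=0$ if $t$ is interior.}\smallskip

\begin{proof}
Apply Brouwer's theorem to the map sending $t$ to the projection of $t-Z(t)$ on the cube.
\end{proof}

\textbf{Result 3 (Equilibrium)}: \textit{Every market has exactly one equilibrium. It is smooth in $(n,m)$, and analytic if the structure is analytic.} (For existence and uniqueness c.f. Galichon, Kominers and Weber 2019; the uniqueness argument is that of Berry, Gandhi and Haile 2013.)\smallskip

\begin{proof}
Let $Z_{xy}(t)=n_xQ^x_y(U^x)-m_yR^y_x(V^y)$, and let $t^K$, $K=1,2,\dots$, be given by Result 2. Suppose no $t^K$ is interior. Pass to a subsequence on which every coordinate converges in $[-\infty,\infty]$. By symmetry, we may assume that the set $S$ of cells tending to $+\infty$ is nonempty. Take a row $x$ that meets $S$. Along a further subsequence, let $(x,y)$ be the cell of $S$ in that row with the highest utility for men. This utility is bounded below, and men's utilities outside $S$ are bounded above. By Result 1(c), $Q^x_y$ is bounded away from zero, whereas $R^y_x\to0$ because $v_{xy}\to-\infty$. So eventually $Z_{xy}>0$ and $t^K_{xy}>-K$, contradicting Result 2. This proves existence.

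Let $t$ and $t'$ be equilibria, and suppose $S=\{(x,y):t'_{xy}>t_{xy}\}$ is nonempty. By Result 1(a), passing from $t$ to $t'$ strictly raises the mass of men who choose cells in $S$, and lowers the mass of women who do so. This contradicts (\ref{eq}). Exchanging $t$ and $t'$ gives $t=t'$.

Finally, the Jacobian of $Z$ in $t$ has nonpositive off-diagonal entries and strictly positive column sums, again by Result 1(a). It is therefore nonsingular, and the implicit function theorem applies.
\end{proof}

\textbf{Result 4 (Local Representation)}: \textit{Let $Q_0,\dots,Q_J$ be smooth functions near $U^0\in\mathbb{R}^J$ that sum to one. Suppose that $\partial_kQ_j=\partial_jQ_k$ for $j,k\geq1$, and that the inequalities in Result 1(a), including $Q_j>0$, hold at $U^0$. Then some taste distribution satisfying (A1) has these choice probabilities near $U^0$.}\smallskip

\begin{proof}
For $w\in\mathbb{R}^{J+1}$ near $w^0=(0,U^0)$, put $P_j(w)=Q_j(w_1-w_0,\dots,w_J-w_0)$. Call a smooth family $(P_0,\dots,P_J)$ \textit{admissible} if it is unchanged when a constant is added to all coordinates of $w$, and $\partial_kP_j=\partial_jP_k$ for all $0\leq j,k\leq J$. Our family is admissible, since for $j\geq1$,
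\[
\partial_0P_j=-\sum_{k\geq1}\partial_kQ_j=-\sum_{k\geq1}\partial_jQ_k=\partial_jP_0 .
\]
For an admissible family and a nonempty $T\subseteq\{0,\dots,J\}$, define
\[
M_T[P]=(-1)^{|T|-1}\partial_{T\setminus\{j\}}P_j,\qquad j\in T.
\]
This does not depend on the choice of $j$. It is linear in $P$, and $\partial_kM_T=-M_{T\cup\{k\}}$ for $k\notin T$. The hypotheses say that $M_T[P](w^0)>0$ for every $T$ (take $j=0$ when $0\in T$).

For a taste density $f\geq0$ of any finite mass, let $P^f_j(w)$ be the mass of people for whom $j$ maximizes $w_j+\varepsilon_j$. This family is smooth and admissible when $f$ is a multiple of the logit density, or is smooth with compact support. We subtract such families from $P$ until nothing is left.

First subtract a positive multiple of the logit family, small enough that all $M_T(w^0)$ stay positive. Then treat the sets $T$ one at a time, in order of decreasing size. We maintain the following property of the remainder, still called $P$: for sets already treated, $M_T$ vanishes near $w^0$, and for the others, $M_T(w^0)>0$.

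Let $T$ be the next set, and fix $j\in T$. All strict supersets of $T$ have been treated, so $M_T$ does not depend on $w_k$ for $k\notin T$. Hence $M_T=\rho((w_j-w_k)_{k\in T\setminus\{j\}})$, with $\rho$ smooth and positive near the point $\xi^0$ corresponding to $w^0$. In the coordinates $\xi_k=\varepsilon_k-\varepsilon_j$, $k\neq j$, define
\[
f(\xi)=(\chi\rho)(\xi_{T\setminus\{j\}})\prod_{k\notin T}\kappa_k(\xi_k).
\]
Here $0\leq\chi\leq1$ is smooth, equals one near $\xi^0$, and is supported in a cube of small side $\ell$. Each $\kappa_k$ is a smooth probability density with compact support below $w^0_j-w^0_k-1$. If $T=\{j\}$, then $\rho$ is a positive constant and $\chi=1$.

Near $w^0$, everyone in this group prefers $j$ to each option outside $T$. Therefore $M_{T'}[P^f]=0$ there unless $T'\subseteq T$. Also $M_T[P^f]=\chi\rho=M_T[P]$ near $w^0$. Now let $T'\subsetneq T$ be nonempty, and take $i\in T'$. The differences $(\varepsilon_k-\varepsilon_i)_{k\in T\setminus\{i\}}$ have a density bounded by $\sup\chi\rho$ and supported in a cube of side $2\ell$. The quantity $M_{T'}[P^f](w^0)$ integrates this density over $|T|-|T'|\geq1$ coordinates, so it is $O(\ell)$. For small $\ell$, the remainder $P-P^f$ thus has the required property, with $T$ now treated.

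After the last step, $P_j=M_{\{j\}}=0$ near $w^0$ for all $j$. The sum of the subtracted densities therefore generates the original family near $w^0$. It is smooth and positive, has smooth choice probabilities, and has mass $\sum_jQ_j=1$.
\end{proof}

\begin{center}
\textbf{Proof of Lemma 1}
\end{center}

\begin{proof}
Relabel types so that the first row and first column of $t$ are prescribed. These determine $q^1=Q^1(U^1)$ and $r^1=R^1(V^1)$. Put $\mu_{x1}=r^1_x/r^1_1$ and $\mu_{1y}=q^1_y/q^1_1$. For any values $t$ of the remaining terms, define populations by
\[
n_x(t)=\frac{\mu_{x1}}{Q^x_1(U^x)},\qquad m_y(t)=\frac{\mu_{1y}}{R^y_1(V^y)}.
\]
Then $n_1=1/q^1_1$ and $m_1=1/r^1_1$ are constant, and (\ref{eq}) holds throughout the first row and column. It remains to find a zero of
\[
Z_{xy}(t)=n_x(t)Q^x_y(U^x)-m_y(t)R^y_x(V^y),\qquad x,y\geq2.
\]
Let $t^K$, $K=1,2,\dots$, be given by Result 2, and suppose that none is interior. Pass to a subsequence on which every coordinate converges in $[-\infty,\infty]$, the most numerous of the $X+Y$ types is always the same, and each type's option of highest systematic utility is always the same. At least one coordinate diverges.

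\textit{Step 1: populations are bounded.} If not, the largest tends to infinity along a further subsequence. By symmetry, suppose it is $n_x$. Then $Q^x_1\to0$. Since $u_{x1}(t_{x1})$ is fixed, Result 1(c) shows that the highest systematic utility of type $x$ is unbounded above. It is therefore attained in a free cell $(x,y)$ with $t^K_{xy}\to+\infty$. This option has gap zero, so $Q^x_y$ is bounded away from zero. On the other hand, $v_{xy}\to-\infty$, so $R^y_x\to0$. As $m_y\leq n_x$, eventually
\[
Z_{xy}\geq n_x(Q^x_y-R^y_x)>0 .
\]
This contradicts Result 2, because $t^K_{xy}>-K$.

\textit{Step 2: no coordinate diverges.} By Step 1, all $Q^x_1$ and $R^y_1$ are bounded away from zero. The utilities of these options are fixed, so by Result 1(c) all systematic utilities are bounded above. By symmetry, suppose that a diverging coordinate has $t^K_{xy}\to+\infty$. Then $u_{xy}$ is also bounded below, so $Q^x_y$ is bounded away from zero, while $R^y_x\to0$. Since $n_x\geq\mu_{x1}$ and $m_y$ is bounded, eventually $Z_{xy}>0$. This again contradicts Result 2.

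Hence some $t^K$ is interior and solves $Z=0$. Together with the prescribed terms, it is the equilibrium of the market $(n(t^K),m(t^K))$.
\end{proof}

\begin{center}
\textbf{Proof of Theorem 1}
\end{center}

\begin{proof}
Let $\mathcal{U}^x=\prod_y(-\infty,\bar u_{xy})$ and $\mathcal{V}^y=\prod_x(-\infty,\bar v_{xy})$. Suppose the matching functions agree. By Lemma 1, the set of values of $q^x$ over all markets equals both $Q^x(\mathcal{U}^x)$ and $\tilde Q^x(\tilde{\mathcal{U}}^x)$. By Result 1(b),
\[
\Lambda^x=(\tilde Q^x)^{-1}\circ Q^x
\]
is a diffeomorphism from $\mathcal{U}^x$ onto $\tilde{\mathcal{U}}^x$. Define $\Gamma^y=(\tilde R^y)^{-1}\circ R^y$ likewise. In every market, $\tilde U^x=\Lambda^x(U^x)$ and $\tilde V^y=\Gamma^y(V^y)$.

\textit{Step 1: level sets.} Take $U,U'\in\mathcal{U}^x$ with $U_y=U'_y$, and choose $V\in\mathcal{V}^y$ with $(U_y,V_x)\in\mathcal{F}_{xy}$. By Lemma 1, one market has $(U^x,V^y)=(U,V)$ and another has $(U^x,V^y)=(U',V)$. Consequently both
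\[
(\Lambda^x_y(U),\Gamma^y_x(V))\quad\text{and}\quad(\Lambda^x_y(U'),\Gamma^y_x(V))
\]
lie on the strictly decreasing curve $\tilde{\mathcal{F}}_{xy}$. So $\Lambda^x_y(U)=\Lambda^x_y(U')$. Thus $\Lambda^x_y(U)=\lambda_y(U_y)$ for a smooth function $\lambda_y$ of one variable.

\textit{Step 2: scale.} Differentiate the identity $\tilde Q^x(\Lambda^x(U))=Q^x(U)$. For $k\neq y$,
\[
\partial_k\tilde Q^x_y\cdot\lambda_k'(U_k)=\partial_kQ^x_y,\qquad
\partial_y\tilde Q^x_k\cdot\lambda_y'(U_y)=\partial_yQ^x_k .
\]
Both Jacobians are symmetric, with strictly negative off-diagonal entries. Hence $\lambda_k'(U_k)=\lambda_y'(U_y)>0$ on $\mathcal{U}^x$. This set is a product of intervals and $Y\geq2$, so all these derivatives equal one constant $\alpha_x>0$. Therefore $\Lambda^x_y(U)=\alpha_xU_y+\gamma_{xy}$. By symmetry, $\Gamma^y_x(V)=\beta_yV_x+\delta_{xy}$.

\textit{Step 3: frontiers and tastes.} By Lemma 1, every point of $\mathcal{F}_{xy}$, and every point of $\tilde{\mathcal{F}}_{xy}$, occurs in some market. This gives (a) and the last assertion of the theorem. Next, with $\gamma_x=(\gamma_{xy})_y$,
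\[
\Pr(\tilde\varepsilon^x\leq-\alpha_xU-\gamma_x)=\tilde Q^x_0(\Lambda^x(U))=Q^x_0(U)=\Pr(\varepsilon^x\leq-U),\qquad U\in\mathcal{U}^x .
\]
So $\tilde\varepsilon^x$ and $\alpha_x\varepsilon^x-\gamma_x$ have the same distribution function at all points strictly above the censoring thresholds of the second structure. By continuity, they also agree at points weakly above them. This is (b) for men, and the argument for women is the same.

Conversely, assume (a) and (b). For $U\in\mathcal{U}^x$, an option whose taste is censored has negative utility both before and after censoring. Censoring thus changes no choice, and (b) gives $\tilde Q^x(\alpha_xU+\gamma_x)=Q^x(U)$ on $\mathcal{U}^x$. The same holds for women. By (a), the affine image of an equilibrium of the first structure is then an equilibrium of the second, with the same masses of couples. Equilibria are unique, so the matching functions agree.
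\end{proof}

\begin{center}
\textbf{Proof of Lemma 2}
\end{center}

\begin{proof}
Fix $(x,y)$ and drop these labels from $q,r,a,b,\tau,\sigma$. By regularity, $z\mapsto(q,r)$ is locally an embedding onto a hypersurface with normal $(a,b)$. Since $b_x>0$, this hypersurface is a graph $r_x=\Psi(q,r_{-x})$, with $\partial\Psi/\partial q_k=-a_k/b_x$. In particular, $(q,r_{-x})$ are local coordinates for markets, and $q$ is a submersion. Since $a_y>0$, the same argument shows that $r$ is a submersion.

Let $r^0_{-x}$ be the value at $z^0$, and put
\[
\tau(q)=-\Psi(q,r^0_{-x}).
\]
By (i), the direction of $a$ does not depend on $r_{-x}$. So $\nabla\tau(q)$ is a positive multiple of $a$ at every nearby market, and $\tau$ solves (\ref{pde}).

As $\partial\tau/\partial q_y>0$, we can use $(\tau,q_{-y},r_{-x})$ as coordinates on a small box. The gradient of $\Psi$ in $q$ is a negative multiple of $\nabla\tau$. In the new coordinates, $\Psi$ is therefore independent of $q_{-y}$ and has a negative derivative in $\tau$. Solving $r_x=\Psi$ for $\tau$ gives $\tau=\sigma(r)$, with $\sigma$ smooth. Differentiating this identity in $z$ shows that $(\nabla\tau,-\nabla\sigma)$ solves (\ref{null}). It is thus a positive multiple of $(a,b)$.

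If $(\tilde\tau,\tilde\sigma)$ is another such pair, then $\nabla\tilde\tau$ is a positive multiple of $\nabla\tau$. Locally, therefore, $\tilde\tau=\vartheta\circ\tau$ with $\vartheta'>0$. Since $r$ is a submersion, $\tilde\sigma=\vartheta\circ\sigma$ as well.
\end{proof}

\begin{center}
\textbf{Proof of Theorem 2}
\end{center}

\begin{proof}
\textit{Necessity.} Suppose a structure generates $\mu$ near $z^0$, and define
\[
\tau^*_{xy}(q)=u_{xy}^{-1}\big([(Q^x)^{-1}(q)]_y\big),\qquad
\sigma^*_{xy}(r)=v_{xy}^{-1}\big([(R^y)^{-1}(r)]_x\big).
\]
In each market both equal the equilibrium term, so $(\nabla\tau^*_{xy},-\nabla\sigma^*_{xy})$ solves (\ref{null}). Its two blocks are positive multiples of row $y$ of $(DQ^x)^{-1}$ and row $x$ of $(DR^y)^{-1}$. The first block is a function of $q^x$ alone. Condition (i) now follows from Result 1(b).

The pair $(\tau^*_{xy},\sigma^*_{xy})$ has the properties in Lemma 2, so it suffices to check (ii) and (iii) for this pair. For it, $\hat Q^x=Q^x\circ(u_{xy})_y$ and $\hat R^y=R^y\circ(v_{xy})_x$. Symmetry of the Jacobians gives (ii), with $g_{xy}=u_{xy}'$ and $h_{xy}=-v_{xy}'$. Result 1(a) and $u_{xy}'>0>v_{xy}'$ give (iii). Under TU we have $g_{xy}=h_{xy}$, and relabelling the terms preserves this equality.

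\textit{Sufficiency.} Assume (i)--(iii). Near $t_{xy}(z^0)$, let $u_{xy}$ be a primitive of $g_{xy}$ and $v_{xy}$ a primitive of $-h_{xy}$. Shrinking the interval if necessary, extend them to functions satisfying (A2). If $g_{xy}=h_{xy}$, choose the extension so that $u_{xy}+v_{xy}$ is constant. Define locally
\[
Q^x(U)=\hat Q^x\big(u_{x1}^{-1}(U_1),\dots,u_{xY}^{-1}(U_Y)\big),\qquad
R^y(V)=\hat R^y\big(v_{1y}^{-1}(V_1),\dots,v_{Xy}^{-1}(V_X)\big).
\]
By (ii), these maps have symmetric Jacobians. By (iii) and positivity of all shares, they satisfy the sign conditions of Result 4. That result supplies taste distributions satisfying (A1) which generate them locally. In the resulting structure, for $z$ near $z^0$, the terms $t(z)$ satisfy
\[
n_xQ^x_y(U^x)=n_xq^x_y(z)=\mu_{xy}=m_yr^y_x(z)=m_yR^y_x(V^y).
\]
So $t(z)$ is the equilibrium, and the matching function equals $\mu$ near $z^0$.

\textit{Uniqueness.} By the necessity part and Lemma 2, the utilities of any rationalizing structure are locally functions of the $t_{xy}(z)$, whose derivatives give a solution $(\tilde g,\tilde h)$ of (ii). The cross-derivatives in (ii) are nonzero by (iii). Hence $\tilde g_{xy}(t_{xy})/g_{xy}(t_{xy})=\tilde g_{xk}(t_{xk})/g_{xk}(t_{xk})$ on an open box, and these ratios equal a constant $\alpha_x>0$. Similarly $\tilde h_{xy}=\beta_yh_{xy}$. Integrating gives (\ref{util}).
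\end{proof}

\begin{center}
\textbf{Proof of Proposition 2}
\end{center}

\begin{proof}
The Jacobian in Result 3 is nonsingular and equilibria are unique. So the implicit function theorem, with $\omega$ as a continuous parameter, makes $\mu$ continuous in $(n,m,\omega)$. Since $\Omega$ is compact, the set of triples $(n,m,\mu(n,m,\omega))$ is closed in $\mathbb{R}_{++}^{X+Y}\times\mathbb{R}^{XY}$. By the support assumption, it is exactly the support of the data.

The two models therefore generate the same set of pairs $(q^x,r^y)$. Applying Lemma 1 in each state shows that this set is
\begin{equation}
\big\{(Q^x(U),R^y(V)):\ V_x=\phi_{xy}(U_y,\omega)\text{ for some }\omega\in\Omega\big\}. \label{rel}
\end{equation}
Its projections are $Q^x(\mathbb{R}^Y)$ and $R^y(\mathbb{R}^X)$. Hence the maps $\Lambda^x$ and $\Gamma^y$ in the proof of Theorem 1 are diffeomorphisms of $\mathbb{R}^Y$ and $\mathbb{R}^X$.

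Suppose $U_y=U'_y$. By (\ref{rel}), the vectors $Q^x(U)$ and $Q^x(U')$ are paired with the same set of vectors $r^y$. Describe this set using the second model, and take the largest value of $\tilde V_x$ on it. We obtain
\[
\max_{\omega\in\tilde\Omega}\tilde\phi_{xy}(\Lambda^x_y(U),\omega)=\max_{\omega\in\tilde\Omega}\tilde\phi_{xy}(\Lambda^x_y(U'),\omega).
\]
These maxima are attained, so $s\mapsto\max_\omega\tilde\phi_{xy}(s,\omega)$ is strictly decreasing. Thus $\Lambda^x_y(U)=\Lambda^x_y(U')$. The same argument applies to $\Gamma^y_x$, using the inverses of the functions $\phi_{xy}(\cdot,\omega)$, which are also jointly continuous. Step 2 of the proof of Theorem 1 now shows that $\Lambda^x$ and $\Gamma^y$ have the stated affine form. The display in Step 3 gives the relation between the taste distributions.

If both models are TU, compactness makes $U^x_y+V^y_x$ and $\alpha_xU^x_y+\beta_yV^y_x$ bounded over all markets. By Lemma 1, $U^x_y$ is unbounded. Hence $\alpha_x=\beta_y$ for all $x,y$.
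\end{proof}

\end{document}
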